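\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\integers}{\mathbb Z}
\newcommand{\free}{\mathbb F}
\newcommand{\prob}{\mathbb P}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{problem}{Problem}

\theoremstyle{remark}
\newtheorem{claim}{Claim}

\title{A non-exact group with a locally finite cubulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit finitely generated group that is not exact, and yet acts freely on a locally finite CAT(0) cube complex.
\end{abstract}

\maketitle

It is a long-standing problem whether Thompson's groups are exact (see e.g.\ \cite{AGS}), or equivalently \cite{GK,Ozawa}, whether they have Yu's property~A \cite{Yu}. These groups act properly on locally finite CAT(0) cube complexes \cite{Farley03,Farley05}, and every group acting properly on a \emph{finite dimensional} CAT(0) cube complex is exact \cite{BCGNW}. This raises the question of whether local finiteness can replace finite dimensionality. We show that it cannot.

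The closest earlier result is due to Osajda \cite{Osajda}. Building on \cite{AGSp,AO}, he used graphical small cancellation to obtain non-exact groups acting properly on CAT(0) cube complexes. His walls come from $\integers/2$-homology covers of larger and larger graphs, and they yield cubes of unbounded dimension at a vertex. Our group is of a different kind. It is a recursively defined relative of Hall's wreath powers \cite{Hall}, and its walls resemble those used for wreath products in \cite{CSV}. The proof that it is not exact uses an extremal subgraph in the manner of Koml\'os and Szemer\'edi \cite{KS}, and Carne's estimate for reversible random walks \cite{Carne}.

\begin{thm}\label{thm:main}
There is a f.g.\ left-orderable group $G$ that acts freely (and hence metrically properly) on a locally finite CAT(0) cube complex, and is not exact.
\end{thm}

\begin{proof}
An absolute constant $i_0\geq 6$ will be chosen in Claim~\ref{cl:walk}. Put
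\[
D=32\cdot 8^{i_0},\qquad d=5D,\qquad K=(7d)^4 .
\]
Let $\free$ be the free group on generators $a_{s,k}$, where $s\in\{1,\dots,d\}$ is the \emph{slot} and $k\in\{1,\dots,K\}$ is the \emph{color}. A \emph{site} is a pair $(x,s)$ with $x\in\free$. The edge from $x$ to $xa_{s,k}$ in the Cayley tree has site $(x,s)$ and color $k$.

For each $i\geq 0$ we define a partition of the sites into \emph{$i$-classes}, a linear order on the $i$-classes, and a set of colors $\chi(m,\ell)=\chi(\ell,m)$ for any two distinct $i$-classes. All three will be $\free$-invariant. Given these, an \emph{$i$-lamp} is a pair $\lambda=(m,k)$ consisting of an $i$-class and a color. A \emph{$\lambda$-edge} is an edge of color $k$ whose site lies in $m$. The \emph{value} $x(\lambda)$ is the signed number of $\lambda$-edges on the path from $1$ to $x$. Note that the differences $y(\lambda)-x(\lambda)$ are $\free$-equivariant. We say that
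\[
(m,k)\ \text{\emph{controls}}\ \ell\qquad\text{if}\qquad m<\ell\ \text{ and }\ \chi(m,\ell)\neq\{k\}.
\]
The $0$-classes are the sets $\free\times\{s\}$, ordered by $s$, and for these $\chi$ is the set of all colors. The $(i+1)$-classes are the \emph{children} of the $i$-classes, defined as follows.
\begin{itemize}
\item Two sites $(x,s),(y,s)$ of an $i$-class $B$ lie in the same child of $B$ if and only if $x$ and $y$ agree on every $i$-lamp that controls $B$.
\item If these sites lie in distinct children $m,\ell$, let $\Delta(m,\ell)$ be the nonzero, finitely supported vector $(y(\lambda)-x(\lambda))_\lambda$ indexed by the $i$-lamps that control $B$. Order the $i$-lamps by class and then by color. Declare $m<\ell$ if the first nonzero entry of $\Delta(m,\ell)$ is positive, and let $\chi(m,\ell)$ be the set of colors occurring in its support.
\item Children of distinct $i$-classes inherit $<$ and $\chi$ from their parents.
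\end{itemize}

Two sites lie in the same \emph{class} if they lie in the same $i$-class for all $i$. We write $c(x,s)$ for the class of a site, and $c(e)$ for the class of the site of an edge $e$. Classes inherit $<$ and $\chi$, and we define \emph{lamps}, their edges, their values and control as before. Each $i$-class is an interval of classes, and the value of an $i$-lamp is the sum of the values of the lamps that it contains. Control is inherited: if $m,\ell$ lie in distinct $i$-classes $m_i,\ell_i$, then $(m,k)$ controls $\ell$ if and only if $(m_i,k)$ controls $\ell_i$. A lamp is \emph{below} $\ell$ if its class is less than $\ell$.

\begin{claim}\label{cl:basic}
The classes have the following properties.
\begin{itemize}
\item[(a)] All $x$ with $c(x,s)=\ell$ have the same values on the lamps that control $\ell$. We call these values the \emph{location} of $\ell$.
\item[(b)] Two classes of the same slot are equal if their locations are restrictions of one function on the lamps. In particular, a class $\ell$ of slot $s$ equals $c(x,s)$ if and only if $x$ agrees with the location of $\ell$.
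\item[(c)] Suppose $x,y$ agree on all lamps below a class $m$. Then either $c(x,s)=c(y,s)$, or both exceed $m$ and $\chi(m,c(x,s))=\chi(m,c(y,s))$.
\item[(d)] If $m<m'<\ell$ and $\chi(m,\ell)=\{k\}$ and $\chi(m',\ell)=\{k'\}$, then
\begin{equation}\label{eq:coherent}
k=k',\qquad\text{or}\qquad k\in\chi(m,m')\ \text{ and }\ |\chi(m,m')|\leq 2 .
\end{equation}
\end{itemize}
\end{claim}

For (a), let $(x,s),(y,s)\in\ell$. Choose $i$ so that $\ell$ and the finitely many other classes on which $x,y$ differ lie in distinct $i$-classes. If $x,y$ differed on a lamp controlling $\ell$, they would differ on an $i$-lamp controlling $\ell_i$. The two sites would then lie in distinct $(i+1)$-classes.

For (b), choose sites $(x,s),(y,s)$ in the two classes, and suppose they share an $i$-class $B$. Every lamp contained in an $i$-lamp that controls $B$ controls both classes, so $x,y$ agree on it. Thus the sites share an $(i+1)$-class, and we conclude by induction.

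For (c), suppose the sites lie in distinct children of an $i$-class $B$. Then $x,y$ differ on a lamp whose $i$-class is less than $B$. This lamp is not below $m$, so $m_i<B$. Hence both classes exceed $m$, and both sets equal $\chi(m_i,B)$.

For (d), let $i$ be least with $m_i\neq\ell_i$. Then $i\geq1$, and all three classes lie in $\ell_{i-1}$. If $m'_i=m_i$ then $k=k'$. If $m'_i=\ell_i$ then $\chi(m,m')=\{k\}$. Otherwise $\Delta(m_i,m'_i)=\Delta(m_i,\ell_i)-\Delta(m'_i,\ell_i)$, so $\chi(m,m')=\{k,k'\}$ unless $k=k'$.

\medskip
We can now define $G$. The ends of an edge of slot $s$ differ on one lamp only, and that lamp does not control its own class. So $c(\cdot,s)$ is the same at both ends. Thus multiplying $x$ on the right by $a_{s,k}^{\pm1}$ adds $\pm1$ to the lamp $(c(x,s),k)$, and $c(x,s)$ depends only on the lamp values of $x$. The relation of agreeing on all lamps is therefore invariant under right multiplication as well as left multiplication. Let $G$ be the quotient of $\free$ by this relation, and let $X$ be its Cayley graph. Sites, classes and values descend to $X$, and $G$ acts on the lamps preserving their order. The sign of the first nonzero difference $y(\lambda)-x(\lambda)$ defines a left-invariant order on $G$. In particular $G$ is torsion-free.

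\begin{claim}
The group $G$ acts freely on a locally finite CAT(0) cube complex.
\end{claim}

A \emph{region} is the vertex set of a component of the subgraph of $X$ induced on $\{x: x(\lambda)\geq n\}$ or on $\{x: x(\lambda)\leq n\}$, for some lamp $\lambda$ and $n\in\integers$. A region and its complement form a \emph{wall}. Each edge leaves at most two regions. So any two distinct vertices are separated by finitely many walls, and by at least one.

Let $C$ be the dual CAT(0) cube complex \cite{Sageev,Nica,CN}. A vertex of $C$ is a choice of one side of each wall, such that the chosen sides pairwise intersect and all but finitely many contain $1$. The distance between two vertices in $C^1$ is the number of walls on which they differ. The vertices of $X$ embed equivariantly in $C$. We fix a vertex $v$ of $X$ and show that the balls about $v$ in $C^1$ are finite. We need two observations.

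\smallskip
$(*)$ \emph{Let $U$ be a region defined by $\lambda$, and let $\mu\neq\lambda$ be a lamp such that some $\mu$-edge has an end in $U$. Then for each $y\in U$, adding $\pm1$ to $y(\mu)$ gives the values of another vertex of $U$.}

Indeed, let $\mu=(m,k)$ have slot $s$. Take a path in $U$ from $y$ to a vertex $y'$ with $c(y',s)=m$. Let $u$ be the word obtained from its label by deleting the letters of all edges of class $\geq m$. By Claim~\ref{cl:basic}(c), reading $u$ from $y$ makes the same changes below $m$ as the original path, and no other changes, and $c(yu,s)=m$. For the same reason, reading $ua_{s,k}^{\pm1}u^{-1}$ from $y$ has the net effect of adding $\pm1$ to $\mu$. This path stays in $U$, since $\lambda$ takes only values that it took on the original path.

\smallskip
An \emph{$r$-chain} is a sequence of regions $v\in U_1\subsetneq\dots\subsetneq U_r$. Let $\Lambda_0=\emptyset$. For $r\geq1$ let $\Lambda_r$ consist of the lamps $\mu$ such that for every $r$-chain, some $\mu$-edge has an end in $U_r$. Let $Q_r$ be the set of integer functions on the lamps that agree with $v$ outside $\Lambda_r$, and differ from $v$ by at most $r$ at each lamp of $\Lambda_r$.

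\smallskip
$(**)$ \emph{If no member of $Q_r$ takes the value $a$ at $\mu$, then some $(r+1)$-chain is disjoint from $\{x:x(\mu)=a\}$.}

Say $a>v(\mu)$. The components of $v$ in $\{x(\mu)\leq n\}$ for $v(\mu)\leq n<a$ form a chain. This suffices if $a-v(\mu)>r$. Otherwise $r\geq 1$ and $\mu\notin\Lambda_r$, so some $r$-chain meets no $\mu$-edge. Its last term is properly contained in the component of $v$ in $\{x(\mu)\leq v(\mu)\}$, and we append that component.

\smallskip
If $(\ell,k)\in\Lambda_{r+1}$, then by $(**)$ and Claim~\ref{cl:basic}(a), the location of $\ell$ is the restriction of a member of $Q_r$. Hence $|\Lambda_{r+1}|\leq dK|Q_r|$ by Claim~\ref{cl:basic}(b). By induction, all $\Lambda_r$ and $Q_r$ are finite.

We next show that for all but finitely many regions $U$, some $(r+1)$-chain lies on one side of the wall of $U$. Let $U$ be defined by $\lambda$ and $n$. Each edge leaving $U$ is a $\lambda$-edge with an end in $\{x(\lambda)=n\}$. As regions are connected, the required chain exists unless $\lambda\in\Lambda_{r+1}$ and $|n-v(\lambda)|\leq r$. Fix one of these finitely many pairs $(\lambda,n)$, and choose $y\in U$ with $y(\lambda)=n$. By $(*)$ we may assume that for each $\mu\neq\lambda$, either $y(\mu)=v(\mu)$ or $\mu$ is constant on $U$. By $(**)$, some $(r+1)$-chain is disjoint from $U$ unless $y$ agrees away from $\lambda$ with a member of $Q_r$. This leaves finitely many $y$, and hence finitely many $U$.

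Suppose a wall has an $(r+1)$-chain on one side, and a vertex of $C$ chooses the other side. This vertex must choose the complement of each region in the chain, so its distance from $v$ exceeds $r$. Thus the vertices within distance $r$ of $v$ differ from $v$ only on a fixed finite set of walls. Hence balls are finite and $C$ is locally finite. Since $v$ has trivial stabilizer, all cube stabilizers are finite. They are trivial as $G$ is torsion-free.

\medskip
It remains to show that $G$ is not exact. We will find finite $d$-regular subgraphs of $X$ that cannot be cut into pieces of bounded diameter without losing many edges. A \emph{coloring} $T$ assigns a color to each class, and a \emph{$T$-edge} is an edge $e$ of color $T(c(e))$. Given a parity $\sigma_\lambda\in\integers/2$ for each lamp, let $X(T,\sigma)$ be the spanning subgraph of $X$ consisting of those $T$-edges along which the value of the lamp $\lambda$ passes between $n$ and $n+1$ with $n\equiv\sigma_\lambda$. It has exactly one edge of each slot at each vertex.

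\begin{claim}\label{cl:finite}
If $T$ is constant on each $j$-class for some $j$, then each component $\Theta$ of $X(T,\sigma)$ is finite.
\end{claim}

Call the classes $c(x,s)$ with $x\in\Theta$ \emph{active}. The only lamps that vary on $\Theta$ are the $(\ell,T(\ell))$ with $\ell$ active, and each takes two values. So it suffices to show that finitely many classes are active. Suppose not. Call an $i$-class \emph{critical} if it contains infinitely many active classes, but only finitely many lie below it. Then some $0$-class is critical. If $B$ is critical, the lamps below $B$ take finitely many joint values on $\Theta$. So only finitely many children of $B$ contain an active class, and one of these is critical. We obtain critical $i$-classes $B_0\supseteq B_1\supseteq\cdots$.

Let $k_0$ be the value of $T$ on $B_j$. Choose $i\geq j$ so that the active classes below $B_j$ lie in distinct $i$-classes. Let $x,y\in\Theta$ have sites $(x,s),(y,s)\in B_{i+1}$ in distinct classes. These sites lie in distinct children of an $h$-class $B'\subseteq B_{i+1}$ with $h>i$. Let $(m,k)$ be an $h$-lamp that controls $B'$ and on which $x,y$ differ. If $m$ were below $B_j$, it would contain the only active class in its $i$-class $m_i$. Then $x,y$ would differ on $(m_i,k)$, which controls $B_i$. This is impossible since both sites lie in $B_{i+1}$. So $m\subseteq B_j$, and therefore $k=k_0$.

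Thus $\chi=\{k_0\}$ for any two active classes in $B_{i+1}$, and no varying lamp in $B_{i+1}$ controls an active class in $B_{i+1}$. By Claim~\ref{cl:basic}(b), the class of a site $(x,s)\in B_{i+1}$ with $x\in\Theta$ is determined by the values of $x$ below $B_{i+1}$. There are finitely many possibilities for these, so $B_{i+1}$ is not critical, a contradiction.

\medskip
A collection of edges of a path is \emph{coherent} if it is empty, or if its classes are distinct and \eqref{eq:coherent} holds whenever $(m',k')$ is the lamp of its highest edge and $(m,k)$ is the lamp of another of its edges. Here edges of a path are counted with multiplicity. For $i\leq I$, a path of length $8^I$ is a concatenation of $8^{I-i}$ subpaths of length $8^i$, which we call its \emph{$i$-blocks}. The path is \emph{layered} if we can mark at least half of its edges, and give each marked edge a \emph{rank} in $\{i_0,\dots,I\}$, so that:
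\begin{itemize}
\item marked edges of lower rank have lower class,
\item in each $i$-block, the marked edges of rank $i$ are coherent.
\end{itemize}

\begin{claim}\label{cl:walk}
Let $\Gamma\subset X$ be a nonempty finite subgraph with at most one edge of each slot at each vertex, and with $|E(\Gamma)|\geq D|V(\Gamma)|$. Suppose $V(\Gamma)$ has diameter at most $4^I$ in $X$, where $I\geq i_0$. Then $\Gamma$ contains a layered path of length $8^I$.
\end{claim}

Let $\rho_\ell(x)$ be the number of lamps controlling $\ell$ at which $x$ differs from the location of $\ell$. This function is $1$-Lipschitz on $X$ and vanishes at the ends of all edges of class $\ell$. We identify subsets of $V(\Gamma)$ with the subgraphs of $\Gamma$ that they induce. For an edge $e$ of $A\subseteq V(\Gamma)$, let
\[
t_A(e)=\min_{\ell\geq c(e)}\ \max_{x\in A}\rho_\ell(x)\ \leq\ 4^I .
\]
This is a nondecreasing function of $c(e)$ and of $A$. Let $w(t)=1+1/\log_2(t+2)$, and let $\Phi(A)=\sum_{e\subset A}w(t_A(e))$. Fix a nonempty $A$ maximizing $\Phi(A)/|A|$, and write $t=t_A$. The maximum is at least $D$, and deleting a vertex $x$ decreases $\Phi$ by at most $2\deg(x)$. So every degree in $A$ is at least $D/2$. For $U\subseteq A$ we have $\Phi(U)+\Phi(A-U)\leq\Phi(A)$, and hence
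\begin{equation}\label{eq:extremal}
\sum_{e\subset U}\big(w(t_U(e))-w(t(e))\big)\leq 2|\partial U|,
\end{equation}
where $\partial U$ is the set of edges between $U$ and $A-U$.

Let $(x_p)_{p\in\integers}$ be the stationary simple random walk on $A$, and let $e_p$ be the edge from $x_p$ to $x_{p+1}$. Let $P$ be its transition operator, acting on $L^2$ of the stationary measure. We will show that for $n\geq6$,
\begin{equation}\label{eq:repeat}
\prob\big(\,t(e_0)\geq4^n\text{ and }c(e_q)=c(e_0)\text{ for some }8^{n-1}<q\leq 8^n\,\big)\leq\epsilon_n ,
\end{equation}
where
\[
\epsilon_n=\sqrt{32\cdot2^{-n}}+4\cdot64^n\exp\big({-}(9/8)^n\big)+8^n(1+3^{-n})^{-4^n}\exp\big(1800n^2(8/9)^n\big).
\]
Fix $n$ and let $L=8^{n-1}$. Call an edge $e$ \emph{$\ell$-special} if $t(e)\geq4^n$ and $c(e)\leq\ell$. The three terms of $\epsilon_n$ correspond to three cases.

First, let $E^+$ be the event that $t(e_0)\geq4^n$ and fewer than $4^n$ of $e_1,\dots,e_L$ are $c(e_0)$-special. Let $E^-$ be the same event for the reversed sequence $e_{-1},e_{-2},\dots$. Given $x_0$, these events are independent and equally likely, so $\prob(E^+)^2\leq\prob(E^+\cap E^-)$. Call a time $p$ \emph{low} if $t(e_p)\geq4^n$ and at most $2\cdot4^n$ of $e_{p-L},\dots,e_{p+L}$ are $c(e_p)$-special. On $E^+\cap E^-$, whichever of the times $0,-1$ has the lower class is low. Among $L$ consecutive times at most $2\cdot 4^n$ are low, as one sees by considering a low time of highest class. Hence $\prob(E^+)^2\leq4\cdot4^n/L=32\cdot2^{-n}$.

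For the other two cases, fix $q\in(L,8L]$ and a class $\ell$. Let $S=\{x\in A:\rho_\ell(x)\leq3^n\}$. Let $u_\ell(x)$ be the probability that a step from $x$ has class $\ell$. Then $\sum_\ell\|u_\ell\|^2\leq1$, and $\rho_\ell$ vanishes on the support of $u_\ell$.

Second, suppose the walk leaves $S$. Carne's identity \cite{Carne} says that $P^h$ is the expectation of $\mathsf T_{|Z_h|}(P)$, where $Z_h$ is a sum of $h$ independent random signs and $\mathsf T_b$ is the Chebyshev polynomial of degree $b$. As $\|\mathsf T_b(P)\|\leq 1$, for $h\leq8^n$ we get
\[
\|1_{A-S}P^hu_\ell\|\leq\prob(|Z_h|>3^n)\|u_\ell\|\leq2\exp\big({-}\tfrac12(9/8)^n\big)\|u_\ell\| .
\]
So for $1\leq p\leq q$, the probability that $c(e_0)=c(e_q)=\ell$ and $x_p\notin S$ is
\[
\langle P^{p-1}u_\ell,\,1_{A-S}P^{q-p}u_\ell\rangle\leq4\exp\big({-}(9/8)^n\big)\|u_\ell\|^2 .
\]
Summing over $p,q,\ell$ gives the second term.

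Third, suppose $c(e_0)=c(e_q)=\ell$, the vertices $x_1,\dots,x_q$ lie in $S$, and at least $4^n$ of $e_1,\dots,e_{q-1}$ are $\ell$-special. Let $\kappa=1/(10n)\leq w(3^n)-w(4^n)$. If $U\subseteq S$, then each $\ell$-special edge of $U$ has $t_U(e)\leq3^n$. By \eqref{eq:extremal}, there are at most $2|\partial U|/\kappa$ such edges. Now let $\psi\geq0$ be supported on $S$ with $\sum_x\deg(x)\psi(x)^2=1$. Put $\mathcal E=\sum_{xy}(\psi(x)-\psi(y))^2$, summed over the edges of $A$. Apply the bound above to the superlevel sets of $\psi^2$ and integrate. Since $ab\leq\min(a,b)^2+|a^2-b^2|$ for $a,b\geq0$, this and Cauchy--Schwarz give
\[
\sum_{xy\ \ell\text{-special}}\psi(x)\psi(y)\ \leq\ \frac3\kappa\sum_{xy}|\psi(x)^2-\psi(y)^2|\ \leq\ \frac3\kappa\sqrt{2\mathcal E}.
\]
Let $\beta=3^{-n}$. Let $P_\beta$ be obtained from $1_SP1_S$ by multiplying the transitions along $\ell$-special edges by $1+\beta$. It is self-adjoint with nonnegative entries. Its Rayleigh quotient at $\psi$ is at most $1-\mathcal E+6\beta\sqrt{2\mathcal E}/\kappa$, so $\|P_\beta\|\leq1+18\beta^2/\kappa^2$. The probability of the third case is therefore at most
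\[
(1+\beta)^{-4^n}\langle u_\ell,P_\beta^{q-1}u_\ell\rangle\leq(1+\beta)^{-4^n}\exp\big(1800n^2(8/9)^n\big)\|u_\ell\|^2 .
\]
Summing over $q,\ell$ completes the proof of \eqref{eq:repeat}.

The sequence $\epsilon_n$ is summable and does not depend on $d$ or $K$. We choose $i_0\geq6$ with $\sum_{n>i_0}\epsilon_n\leq\frac1{16}$. Each step has a prescribed slot with conditional probability at most $2/D$. So $c(e_0)$ recurs within the next $8^{i_0}$ steps with probability at most $2\cdot 8^{i_0}/D=\frac1{16}$.

Define the rank of $e$ to be the least $i\geq i_0$ with $t(e)<4^{i+1}$. Ranks are at most $I$, and edges of lower rank have lower class. An edge $e_p$ of rank $i$ is \emph{fresh} if $c(e_q)\neq c(e_p)$ whenever $0<|q-p|\leq8^i$. By \eqref{eq:repeat} and reversibility, $e_p$ is fresh with probability at least $1-2(\frac1{16}+\frac1{16})=\frac34$. Fix a trajectory in which at least $\frac34$ of the first $8^I$ edges are fresh. We show that these $8^I$ edges form a layered path.

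For each rank $i$ that occurs, apply the definition of $t$ to a highest edge of rank $i$. This gives a class $\ell$ such that $\rho_\ell<4^{i+1}$ on $A$, and $c(e)\leq\ell$ for all $e$ of rank $i$. Consider the fresh edges of rank $i$ in an $i$-block. Their classes are distinct, and each of their lamps has different values at the two ends of the block. So at most $2(4^{i+1}-1)$ of these lamps control $\ell$, and at most one has class $\ell$. Mark the remaining edges. Their lamps $(m,k)$ satisfy $m<\ell$ and $\chi(m,\ell)=\{k\}$, so they are coherent by Claim~\ref{cl:basic}(d). The number of unmarked fresh edges is at most
\[
\sum_{i\geq i_0}8^{I-i}\cdot2\cdot4^{i+1}=16\cdot2^{-i_0}\cdot8^I\leq\tfrac14\cdot8^I .
\]
Thus at least half of the edges are marked.

\begin{claim}\label{cl:count}
Fix $I\geq i_0$. There is a $G$-equivariant rule that, given a coloring $T$, declares some vertices of $X$ \emph{bad}, so that:
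\begin{itemize}
\item[(a)] whether $x$ is bad depends only on the colors $T(c(y,s))$ with $y$ within distance $8^I$ of $x$,
\item[(b)] if the classes are colored independently and uniformly at random, then $x$ is bad with probability at most $\frac1{100}$,
\item[(c)] every layered path of $T$-edges of length $8^I$ contains a bad vertex.
\end{itemize}
\end{claim}

A \emph{route} is a word in an alphabet of $4d$ letters, each of which specifies a slot, a sign, and whether the step is marked. Given $T$, a vertex $x$ and a route $\omega$ determine a path of $T$-edges from $x$ with some edges marked. By Claim~\ref{cl:basic}(c) and induction along the path, the following holds for each route and each class $m$.

\smallskip
$(\dagger)$ \emph{The values of $x$ below $m$ and the colors of the classes below $m$ determine the values below $m$ of all vertices of the path. They also determine which edges have class $\leq m$, the classes of those edges, and $\chi(m,c(e))$ for the other edges $e$.}

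\smallskip
Let $z=K/3$. Let $M_{i_0-1}=1$ and $M_i=8^{4i}K^3M_{i-1}^8$. Then
\begin{equation}\label{eq:M}
\log M_I\ \leq\ 8^I\log K\sum_{i\geq6}(4i+3)8^{-i}\ \leq\ \tfrac14\,8^I\log K .
\end{equation}
We recursively define weights $W_i(x,\omega,\theta)$, where $\omega$ is a route of length $8^i$ and $\theta$ is a class or $\pm\infty$. Call $(x,\theta)$ \emph{$i$-tame} if the average of $W_i(x,\omega,\theta)$ over $\omega$ is at most $M_i$. Let $\widetilde W_i(x,\omega,\theta)$ equal $W_i(x,\omega,\theta)$ if $(x,\theta)$ is $i$-tame, and $0$ otherwise. Start with $W_{i_0-1}=1$. For $i\geq i_0$, let $x_1,\dots,x_8$ and $\omega_1,\dots,\omega_8$ be the initial vertices and routes of the $(i-1)$-blocks of the path, and put
\[
W_i(x,\omega,\theta)=\max\ z^n\prod_{b=1}^8\widetilde W_{i-1}(x_b,\omega_b,\theta').
\]
The maximum is over $\theta'\leq\theta''\leq\theta$, each either $-\infty$ or the class of a marked edge, such that the marked edges with class in $(\theta',\theta'']$ are coherent. The exponent $n$ is the number of these edges.

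The weight $W_i$ is nondecreasing in $\theta$ and equals $1$ at $\theta=-\infty$. By $(\dagger)$ and induction, $W_i$ and $\widetilde W_i$ depend only on $\omega$, $\theta$, the values of $x$ below $\theta$, and the colors of the classes $\leq\theta$. Also by induction, they involve only classes of sites within distance $8^i$ of $x$. Declare $x$ bad if $(x,\infty)$ fails to be $i$-tame for some $i_0\leq i\leq I$. Then (a) holds.

We prove (b). Fix $x$ and a route $\omega$ of length $r=8^i$. Let $\theta'$ be $-\infty$, or the class of the edge at a fixed position in the path. By $(\dagger)$, whether $\theta'=m$ is decided by the colors below $m$. Condition on $\theta'$ and on the colors of all classes $\leq\theta'$. This determines $\prod_b\widetilde W_{i-1}(x_b,\omega_b,\theta')$, and the colors above $\theta'$ remain independent and uniform.

For $n\geq1$, the conditional probability that some interval $(\theta',\theta'']$ yields a coherent collection of exactly $n$ marked edges is at most $rK(3/K)^{n-1}$. To see this, fix the position and the color $k'$ of the highest edge $e$ of the collection, in one of at most $rK$ ways. Let $m_1<m_2<\cdots$ be the classes of marked edges above $\theta'$. By $(\dagger)$, the colors below a class $m$ decide whether $m=m_h<c(e)$, and if so they determine $\chi(m,c(e))$. So for each $h<n$, given the colors below $m_h$, condition \eqref{eq:coherent} leaves at most three of the $K$ equally likely values for $T(m_h)$.

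Let $W^*(y,\omega)=\max_\theta\widetilde W_{i-1}(y,\omega,\theta)$. There are at most $r+1$ choices of position for $\theta'$ and $r+1$ choices for $n$, and $z^n\cdot rK(3/K)^{n-1}\leq rK^2$. Hence
\[
\mathbb E\,W_i(x,\omega,\infty)\ \leq\ 4r^3K^2\ \mathbb E\prod_{b=1}^8W^*(x_b,\omega_b).
\]
For each $T$ and $y$, the average of $W^*(y,\cdot)$ is at most $M_{i-1}$. Indeed, there are finitely many routes and $W_{i-1}$ is monotone in $\theta$, so a single tame $\theta$ attains all the maxima. Averaging over $\omega_8,\omega_7,\dots,\omega_1$ in turn, we see that the average of $W_i(x,\cdot,\infty)$ has expectation at most $4r^3K^2M_{i-1}^8=4M_i/(8^iK)$. By Markov's inequality, $x$ is bad with probability at most $\sum_{i\geq i_0}4/(8^iK)\leq\frac1{100}$.

For (c), consider a layered path of $T$-edges of length $R=8^I$ with no bad vertex. Then $\widetilde W_i=W_i$ at all its vertices. By induction on $i$, an $i$-block with $n$ marked edges of rank $\leq i$ has weight at least $z^n$ whenever $\theta$ is at least as high as their classes. For the inductive step, take $\theta'$ and $\theta''$ to be the highest classes of its marked edges of rank $<i$ and of rank $\leq i$, or $-\infty$ if there are none. So the whole path has weight at least $z^{R/2}$. Since its initial vertex is not bad, \eqref{eq:M} gives
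\[
(4d)^{-R}(K/3)^{R/2}\leq M_I\leq K^{R/4}.
\]
Thus $K^{1/4}\leq4\sqrt3\,d$, whereas $K^{1/4}=7d$.

\begin{claim}
The group $G$ does not have property A. Consequently, $G$ is not exact.
\end{claim}

Suppose it does. Then there are $I\geq i_0$ and probability measures $\xi_x$ on $G$, such that $\xi_x$ is supported within distance $4^I/2$ of $x$, and $\|\xi_x-\xi_y\|_1\leq1$ whenever $x,y$ are adjacent in $X$ (see \cite{HR}).

Choose $j$ so that the finitely many classes of sites within distance $8^I$ of $1$ lie in distinct $j$-classes. Color the $j$-classes independently and uniformly at random, and let $T$ be the resulting coloring of the classes. By Claim~\ref{cl:count}(a,b), the vertex $1$ is bad with probability at most $\frac1{100}$. Choose the parities $\sigma_\lambda$ independently and uniformly as well. The joint law of $X(T,\sigma)$ and the set of bad vertices is $G$-invariant, and all components of $X(T,\sigma)$ are finite by Claim~\ref{cl:finite}.

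Let each bad vertex spread a unit of mass evenly over its component. By invariance, the expected mass sent by $1$ equals the expected mass that it receives. (This is the mass transport principle \cite{LP}.) So for some $T$ and $\sigma$, at most $\frac1{100}$ of the vertices in the component of $1$ are bad. This component is $d$-regular. Deleting its bad vertices leaves a finite graph $\Theta$ with $|E(\Theta)|\geq\frac25d\,|V(\Theta)|$.

We now localize, as in \cite{BNSWW}. For $g\in G$ and $0<a<1$, let $\Gamma_{g,a}$ be the subgraph of $\Theta$ induced on $\{x:\xi_x(g)>a\}$. Its vertex set has diameter at most $4^I$ in $X$. We have $\sum_g\int_0^1|V(\Gamma_{g,a})|\,da=|V(\Theta)|$, and
\[
\sum_g\int_0^1|E(\Gamma_{g,a})|\,da=\sum_{xy\in E(\Theta)}\ \sum_g\min\big(\xi_x(g),\xi_y(g)\big)\ \geq\ \tfrac12|E(\Theta)|\ \geq\ D|V(\Theta)| .
\]
So some nonempty $\Gamma_{g,a}$ satisfies the hypotheses of Claim~\ref{cl:walk}. It contains a layered path of $T$-edges of length $8^I$ with no bad vertex, contradicting Claim~\ref{cl:count}(c).
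\end{proof}

Theorem~\ref{thm:main} does not decide whether Thompson's groups are exact. It shows that a proof of their exactness would have to use more than the existence of a proper action on a locally finite CAT(0) cube complex. Thompson's groups are finitely presented, whereas our construction provides no finite presentation of $G$. This leaves the following question.

\begin{problem}
Is every finitely presented group that acts properly on a locally finite CAT(0) cube complex exact?
\end{problem}

\end{document}
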